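# One cannot hear local symmetry, simple connectivity or orientability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the compact symmetric space $S^2\times U(2)$ is isospectral to a closed manifold that is not locally symmetric. We also construct a simply connected closed manifold isospectral to one with infinite fundamental group, and a closed orientable manifold isospectral to a non-orientable one. If disconnected spaces are allowed, a closed orbifold with singularities can be isospectral to a closed manifold. All the examples are explicit. The orientability example adapts the Klein-four spectral reduction that Kalvin used to evaluate determinants in genus two.

## 1. Introduction

"Isospectral" refers throughout to the Laplace–Beltrami operator on functions, with multiplicities. Manifolds are closed and, except in Theorem 4, connected.

### 1.1 Previously known results

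**Local symmetry.** Can a closed locally symmetric manifold be isospectral to a manifold that is not locally symmetric? Arias-Marco and Schueth record this as an open problem in [AS, §1].

Gordon and Szabó [GS] found such pairs among manifolds *with boundary*. For closed manifolds, the known results point the other way. Constant curvature is audible in dimensions at most five, by results of Berger and Tanno (see [LSS, §2]). Local symmetry is audible among locally homogeneous three-manifolds [LSS].

**The fundamental group.** Isospectral manifolds can have non-isomorphic fundamental groups [V]. Colantonio and Lauret [CL] recently showed that this happens even for spherical space forms, where the two groups necessarily have the same order. An, Yu and Yu [AYY], building on Sutton [Sut], found isospectral simply connected homogeneous spaces that are not homeomorphic, in dimension at least 26.

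I know of no earlier closed isospectral pair in which exactly one member is simply connected. Volume is audible, so such a pair cannot have a common Riemannian cover. In particular, Sunada's theorem [Sun] cannot produce one.

**Orientability and singularities.** Bérard and Webb [BW] constructed Neumann isospectral surfaces *with boundary*, exactly one of which is orientable. They close their paper with two open problems:

- Can a closed orientable manifold be isospectral to a closed non-orientable one?
- Can an orbifold with nonempty singular set be isospectral to a manifold?

Orientability is audible among closed hyperbolic surfaces [DR1]. Local orientability of an orbifold is audible [DGGW, RS]. The spectra on functions and 1-forms together detect singular sets of codimension at most three [G+]. For spaces with boundary, an orbifold can be Dirichlet isospectral to a manifold [H].

### 1.2 New results

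Write $S^n(r)$ for the round sphere of radius $r$, and $\mathbb{RP}^n(r)=S^n(r)/\{\pm1\}$. Give $U(2)$ the bi-invariant metric $\langle X,Y\rangle=-\operatorname{tr}(XY)$. Let
$$B=U(2)/K,\qquad K=\{\operatorname{diag}(1,z):|z|=1\},$$
with the quotient metric. This is a Berger sphere, diffeomorphic to $S^3$. Let $B'$ be $B$ with its metric tensor multiplied by $1/2$.

The main result answers the local symmetry question.

**Theorem 1.** *The six-dimensional manifolds*
$$S^2(1)\times U(2)\qquad\text{and}\qquad B\times\mathbb{RP}^3(2)$$
*are isospectral. The first is a symmetric space. The second is not locally symmetric, and its Ricci tensor is not even a Codazzi tensor.*

*Hence, in every dimension $n\ge6$, none of the following properties of a closed manifold is audible: local symmetry, parallel Ricci tensor, harmonic curvature.*

**Theorem 2.** *The eight-dimensional manifolds*
$$M=B\times B\times S^2(1/\sqrt2)\qquad\text{and}\qquad N=S^1(1/\sqrt2)\times S^2(1)\times S^2(1)\times B'$$
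*are isospectral. The manifold $M$ is simply connected and has positive Ricci curvature, whereas $\pi_1(N)=\mathbb Z$.*

*For every $k\geq1$ there are $k+1$ mutually isospectral manifolds of dimension $8k$ with fundamental groups $1,\mathbb Z,\dots,\mathbb Z^k$.*

**Theorem 3.** *In every dimension $n\ge4$ there are two isospectral closed manifolds, one orientable and the other non-orientable. They are locally homogeneous and have a common Riemannian double cover.*

**Theorem 4.** *There is a closed six-dimensional orbifold with nonempty singular set that is isospectral to a closed manifold. Each of the two spaces has twelve connected components.*

Theorem 3 settles the first Bérard–Webb problem. Theorem 4 settles the second only when disconnected spaces are allowed. I do not settle it for connected closed orbifolds.

### 1.3 Method

For $q=e^{-t}\in(0,1)$, let $Z_X(q)=\sum_j q^{\lambda_j(X)}$ be the heat trace of $X$. It determines the spectrum. It is additive under disjoint unions and multiplicative under Riemannian products. Halving the metric tensor replaces $Z_X(q)$ by $Z_X(q^2)$.

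If $g$ is an isometric involution, the eigenfunctions of $X/\langle g\rangle$ are the $g$-invariant eigenfunctions of $X$. Hence
$$2Z_{X/\langle g\rangle}-Z_X=\operatorname{Tr}\,(g^*q^{\Delta}).\tag{1}$$
For a Klein four-group $V=\{1,h,\sigma,h\sigma\}$ of isometries, averaging gives the Artin–Sunada relation
$$Z_X+2Z_{X/V}=Z_{X/\langle h\rangle}+Z_{X/\langle\sigma\rangle}+Z_{X/\langle h\sigma\rangle}.\tag{2}$$

The key step in Kalvin's paper [K] is that, for a bielliptic genus-two curve, this reduction closes entirely on spheres and tori. Classical theta identities then simplify the result. We adapt the Klein-four reduction in §3 to make two spectra coincide. The arguments of §2 and §4 resemble his in their use of spheres and theta series.

- In §2 the Klein four-group acts on the lattice of highest weights. This reduces the heat traces of $B$ and $U(2)$ to those of round spaces, multiplied by one and the same theta series.
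- In §3 we build an action for which the last two terms of (2) are equal, although $\sigma$ preserves orientation and $h\sigma$ reverses it.
- In §4 we combine (1) with a theta identity for the hexagonal lattice.

## 2. Local symmetry and simple connectivity

### 2.1 The spectra of $U(2)$ and $B$

The irreducible representations of $U(2)$ are indexed by integers $\lambda_1\ge\lambda_2$. The weights of such a representation are
$$(\lambda_1-j,\ \lambda_2+j),\qquad 0\le j\le\lambda_1-\lambda_2,$$
each with multiplicity one. Put $x=\lambda_1+\frac12$ and $y=\lambda_2-\frac12$. The representations are then indexed by the points of
$$\Lambda=(\mathbb Z+\tfrac12)^2$$
with $x>y$, and the dimension is $x-y$.

Let
$$E_1=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad E_2=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad E_3=\begin{pmatrix}0&i\\i&0\end{pmatrix}.$$
The matrices $E_1,E_2,E_3,iI$, each divided by $\sqrt2$, form an orthonormal basis of $\mathfrak u(2)$.

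On the irreducible $SU(2)$-module of dimension $d$, the Casimir element $-\sum E_j^2$ acts by $d^2-1$. The element $iI$ acts by $i(x+y)$. So the Casimir element of $U(2)$ acts by
$$\tfrac12\big((x-y)^2-1+(x+y)^2\big)=x^2+y^2-\tfrac12 .$$
The Laplacian of a bi-invariant metric is the Casimir operator. The Peter–Weyl theorem therefore gives
$$Z_{U(2)}=\sum_{(x,y)\in\Lambda,\ x>y}(x-y)^2\,q^{x^2+y^2-1/2}.\tag{3}$$

The map $U(2)\to B$ is a Riemannian submersion with totally geodesic fibres. So the eigenfunctions of $B$ are the right $K$-invariant eigenfunctions of $U(2)$.

A weight vector is fixed by $K$ exactly when $\lambda_2+j=0$. The space of $K$-fixed vectors thus has dimension one if $\lambda_1\ge0\ge\lambda_2$, and is zero otherwise. Hence
$$Z_B=\sum_{(x,y)\in\Lambda,\ x>0>y}(x-y)\,q^{x^2+y^2-1/2}.\tag{4}$$

Finally, $S^2(1)$ and $\mathbb{RP}^3(2)$ both have eigenvalues $k(k+1)$, with multiplicities $2k+1$ and $(2k+1)^2$ respectively:
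$$Z_{S^2(1)}=\sum_{k\ge0}(2k+1)q^{k(k+1)},\qquad Z_{\mathbb{RP}^3(2)}=\sum_{k\ge0}(2k+1)^2q^{k(k+1)}.\tag{5}$$

### 2.2 The reduction

Put
$$\psi(q)=\sum_{k\ge0}q^{k(k+1)}.$$

**Proposition 5.** *We have*
$$Z_B=\psi\cdot Z_{S^2(1)}\qquad\text{and}\qquad Z_{U(2)}=\psi\cdot Z_{\mathbb{RP}^3(2)}.$$

*Proof.* For functions $f$ and $a$ of polynomial growth, define the absolutely convergent sums
$$\Sigma[f]=\sum_{(x,y)\in\Lambda}f(x,y)\,q^{x^2+y^2-1/2},\qquad \langle a\rangle=\sum_{x\in\mathbb Z+1/2}a(x)\,q^{x^2-1/4}.$$
Then $\Sigma[a(x)b(y)]=\langle a\rangle\langle b\rangle$. Substituting $x=\pm(k+\frac12)$ and using (5) gives
$$\langle1\rangle=2\psi,\qquad\langle|x|\rangle=Z_{S^2(1)},\qquad\langle x^2\rangle=\tfrac12Z_{\mathbb{RP}^3(2)}.$$

The Klein four-group $(x,y)\mapsto(\pm x,\pm y)$ acts freely on $\Lambda$ and preserves $x^2+y^2$. The quadrant $x>0>y$ is a fundamental domain, and on it $x-y=|x|+|y|$. So (4) becomes
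$$Z_B=\tfrac14\Sigma\big[|x|+|y|\big]=\tfrac12\langle|x|\rangle\langle1\rangle=\psi\, Z_{S^2(1)}.$$

The function $(x-y)^2$ is symmetric and vanishes on the diagonal, so (3) equals $\frac12\Sigma[(x-y)^2]$. Averaging over the Klein four-group removes the mixed term $-2xy$. Thus
$$Z_{U(2)}=\tfrac12\Sigma[x^2+y^2]=\langle x^2\rangle\langle1\rangle=\psi\, Z_{\mathbb{RP}^3(2)}.\qquad\square$$

### 2.3 The curvature of $B$

**Lemma 6.** *The Ricci tensor of $B$ has eigenvalues $\frac12,\frac32,\frac32$, and it is not a Codazzi tensor.*

*Proof.* The group $SU(2)$ acts simply transitively and isometrically on $B$. So $B$ is $SU(2)$ with a left-invariant metric. In this metric, the length of $X\in\mathfrak{su}(2)$ is the length in $\mathfrak u(2)$ of its component orthogonal to $\operatorname{diag}(0,i)$.

It follows that $e_1=E_1$, $e_2=E_2/\sqrt2$, $e_3=E_3/\sqrt2$ is an orthonormal frame. Its brackets are
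$$[e_2,e_3]=e_1,\qquad[e_3,e_1]=2e_2,\qquad[e_1,e_2]=2e_3.$$

We use Milnor's formula [M, Theorem 4.3]. For such a frame with structure constants $c_1,c_2,c_3$, put $\mu_i=\frac12(c_1+c_2+c_3)-c_i$. Then the Ricci tensor is diagonal, with entries $2\mu_2\mu_3$, $2\mu_1\mu_3$, $2\mu_1\mu_2$.

Here $(c_1,c_2,c_3)=(1,2,2)$, so $(\mu_1,\mu_2,\mu_3)=(\frac32,\frac12,\frac12)$. With $\eta=g(e_1,\cdot)$ we obtain
$$\operatorname{Ric}=\tfrac32g-\eta\otimes\eta.$$
Since $\eta(e_2)=\eta(e_3)=0$ and $\eta(e_1)=1$,
$$(\nabla_{e_2}\operatorname{Ric})(e_3,e_1)-(\nabla_{e_3}\operatorname{Ric})(e_2,e_1)=-d\eta(e_2,e_3)=\eta([e_2,e_3])=1.$$
So the Codazzi equation fails. $\square$

### 2.4 Proof of Theorem 1

By Proposition 5,
$$Z_{S^2(1)}\,Z_{U(2)}=\psi\,Z_{S^2(1)}\,Z_{\mathbb{RP}^3(2)}=Z_B\,Z_{\mathbb{RP}^3(2)}.$$
So the two products are isospectral.

Round spheres and compact Lie groups with bi-invariant metrics are symmetric spaces. Hence $S^2(1)\times U(2)$ is symmetric.

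Local symmetry implies that the Ricci tensor is parallel. That in turn implies that the Ricci tensor is Codazzi, which is the condition of harmonic curvature. By Lemma 6, a Riemannian product with a factor $B$ has none of these three properties.

For $n>6$, multiply both manifolds by the same flat torus. $\square$

*Check.* Both heat traces begin $1+13q^2+39q^4+58q^6+\cdots$. A direct geometric computation shows that both manifolds have volume $32\pi^4$, scalar curvature $5$, and $|R|^2-|\operatorname{Ric}|^2=2$. This independently confirms that the first three heat invariants agree.

### 2.5 Proof of Theorem 2

The circle $S^1(1/\sqrt2)$ has heat trace $\sum_{n\in\mathbb Z}q^{2n^2}$. We need the classical duplication identity of Gauss and Jacobi,
$$\psi(q)^2=\psi(q^2)\sum_{n\in\mathbb Z}q^{2n^2}.\tag{6}$$

To prove it, note that $(x,y)\mapsto(u,v)=(x+y,x-y)$ maps $\Lambda$ bijectively onto the pairs of integers of opposite parity. Also $x^2+y^2=(u^2+v^2)/2$. Therefore
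$$4\psi(q)^2=\Sigma[1]=2\sum_{u\text{ even}}q^{u^2/2}\sum_{v\text{ odd}}q^{(v^2-1)/2}=4\,\psi(q^2)\sum_{n\in\mathbb Z}q^{2n^2}.$$

Write $s(q)=Z_{S^2(1)}(q)$. By Proposition 5 and scaling,
$$Z_M=\psi(q)^2\,s(q)^2\,s(q^2),\qquad Z_N=\Big(\sum_{n\in\mathbb Z}q^{2n^2}\Big)\,s(q)^2\,\psi(q^2)\,s(q^2).$$
These are equal by (6).

The manifold $M$ is diffeomorphic to $S^3\times S^3\times S^2$, so it is simply connected. It has positive Ricci curvature by Lemma 6. The manifold $N$ is diffeomorphic to $S^1\times S^2\times S^2\times S^3$, so $\pi_1(N)=\mathbb Z$.

For the last assertion, take the products $M^{k-j}\times N^j$ with $0\le j\le k$. $\square$

*Check.* Both heat traces begin $1+8q^2+25q^4+\cdots$, and both scalar curvatures equal $11$.

Multiplying $M$ and $N$ by a round sphere shows that simple connectivity is also inaudible in every dimension $n\ge10$.

## 3. Orientability: proof of Theorem 3

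### 3.1 The manifolds

Let
$$A=\begin{pmatrix}0&0&1\\1&0&1\\0&1&0\end{pmatrix}\in SL_3(\mathbb Z).$$
Its characteristic polynomial is $z^3-z-1$. This has one real root $\alpha>1$ and two non-real roots $\beta,\bar\beta$, with $\alpha|\beta|^2=1$. In particular, no eigenvalue of $A$ has modulus one.

Choose nonzero real-linear forms $\ell:\mathbb R^3\to\mathbb R$ and $\zeta:\mathbb R^3\to\mathbb C$ with $\ell\circ A=\alpha\ell$ and $\zeta\circ A=\beta\zeta$. The forms $\ell,\zeta,\bar\zeta$ belong to distinct eigenvalues, so $(\ell,\zeta)$ identifies $\mathbb R^3$ with $\mathbb R\times\mathbb C$.

On $\widetilde X=(\mathbb R^3/\mathbb Z^3)\times(0,\infty)$, with points $(v,r)$, put
$$g=\frac{d\ell^2+dr^2}{r^2}+r\,|d\zeta|^2 .$$
This metric is locally homogeneous. Indeed, its lift to the universal cover is invariant under translations in $v$ and under the maps $(\ell,\zeta,r)\mapsto(c\ell,c^{-1/2}\zeta,cr)$ for $c>0$.

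The maps
$$h(v,r)=(-v,r),\qquad\sigma(v,r)=(Av,\alpha r)$$
are commuting isometries. They generate a Klein four-group of isometries of the closed connected orientable manifold $X=\widetilde X/\langle\sigma^2\rangle$.

Both $\sigma$ and $h\sigma$ act freely on $X$, because they shift $\log_\alpha r\in\mathbb R/2\mathbb Z$ by $1$. So
$$M_+=X/\langle\sigma\rangle,\qquad M_-=X/\langle h\sigma\rangle$$
are closed Riemannian four-manifolds. They are the mapping tori of $A$ and $-A$. The first is an Inoue surface [I] with its usual locally homogeneous metric.

Since $\det A=1$, the map $\sigma$ preserves orientation, and $M_+$ is orientable. Since $\det(-A)=-1$, the map $h\sigma$ reverses the orientation of the connected manifold $X$. Hence $M_-$ is non-orientable.

### 3.2 Isospectrality

By (1), it suffices to show that $\sigma^*$ and $(h\sigma)^*$ have the same trace on each complex eigenspace $E$ of the Laplacian of $X$. We separate variables along the torus fibres, as was done for three-dimensional Sol-manifolds in [BDV].

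Lift $f\in E$ to $\widetilde X$ and expand it as
$$f(v,r)=\sum_{\xi\in\mathbb Z^3}f_\xi(r)\,e^{2\pi i\xi v},$$
where $\xi$ is a row vector. Invariance under $\sigma^2$ means that $f_{\xi A^2}(r)=f_\xi(\alpha^2r)$ for all $\xi$.

For an orbit $\Omega$ of the group $\langle A^2\rangle$ on $\mathbb Z^3$, let $P_\Omega f$ be the partial sum over $\xi\in\Omega$. This function lies in $E$, for the following reasons.

- It is smooth, because the $f_\xi$ and all their derivatives decay rapidly in $\xi$, locally uniformly in $r$.
- It is $\sigma^2$-invariant, because $\Omega A^2=\Omega$.
- It satisfies the same eigenvalue equation as $f$. Translations in $v$ are isometries of $\widetilde X$, so the Laplacian preserves each Fourier mode.

Since $E$ is finite-dimensional, we obtain a finite orthogonal decomposition
$$E=\bigoplus_\Omega E_\Omega,\qquad E_\Omega=P_\Omega E .$$
The operator $\sigma^*$ maps $E_\Omega$ to $E_{\Omega A}$. The operator $(h\sigma)^*$ maps $E_\Omega$ to $E_{-\Omega A}$.

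Suppose that $\pm\Omega A=\Omega$ for one of the signs, and let $\xi\in\Omega$. Then $\xi A^{2k-1}=\pm\xi$ for some integer $k$. No eigenvalue of $A^{2k-1}$ has modulus one, so $\xi=0$.

Thus only the summand $E_{\{0\}}$ contributes to either trace. Functions in $E_{\{0\}}$ do not depend on $v$, so $h^*$ acts on them as the identity. The two traces are therefore equal, and $M_+$ and $M_-$ are isospectral.

For $n>4$, multiply both manifolds by the same flat torus. $\square$

## 4. Singularities: proof of Theorem 4

Linear relations among orbifold spectra, read as isospectrality of disconnected spaces, were studied by Doyle and Rossetti [DR2]. The relation below involves two different local geometries. This is what lets smooth curvature compensate for a singular set.

### 4.1 The spaces

On any sphere, let $\gamma=\operatorname{diag}(-1,-1,1,\dots,1)$, and let $-1$ denote the antipodal map. Put $C=S^1(1/\sqrt3)$, and define
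$$W=S^3(1)\times S^3(1/\sqrt3),\qquad W_1=W/\langle(-1,-1)\rangle,\qquad W_2=W/\langle(-1,\gamma)\rangle,$$
$$Y=(S^5(1)\times C)/\langle(-1,-1)\rangle,\qquad P=\mathbb{RP}^5(1)\times C.$$
These are all manifolds, because each involution acts freely on the first factor. Let
$$O=\big(S^5(1)/\{\pm1,\pm\gamma\}\big)\times C=P/\langle\gamma\rangle .$$
This Klein-four quotient is an orbifold with singular set $(\mathbb{RP}^3\sqcup\mathbb{RP}^1)\times C$.

We prove that
$$4Z_O+6Z_Y+2Z_{W_2}=9Z_{W_1}+2Z_P+Z_W.\tag{7}$$
Theorem 4 follows by taking the corresponding disjoint unions.

### 4.2 The traces

The traces of an orthogonal map $g$ on the spherical harmonics of degrees $k\geq 0$ have generating function $(1-z^2)/\det(1-zg)$. This gives the following data.

- **On $S^3(1)$**, put $m=k+1$. The eigenvalue is $m^2-1$, with multiplicity $m^2$. The generating function for $\gamma$ is $1/(1-z^2)$. So $\gamma$ has trace $1$ for odd $m$ and trace $0$ for even $m$.
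- **On $S^5(1)$**, put $m=k+2$. The eigenvalue is $m^2-4$, with multiplicity $(m^4-m^2)/12$. The generating function for $\gamma$ is $(1+z)^2/(1-z^2)^3$, whose even part is $\sum_{j\ge0}(j+1)^2z^{2j}$. So $\gamma$ has trace $m^2/4$ for even $m$.

In both cases $-1$ acts by $(-1)^k$. On $S^3(1/\sqrt3)$ the eigenvalues are those of $S^3(1)$ multiplied by $3$. On $C$ the eigenvalues are $3n^2$ for $n\in\mathbb Z$, and $-1$ acts by $(-1)^n$.

Put $w=q^{m^2+3n^2-4}$ and $L=\{(m,n)\in\mathbb Z^2:m\equiv n \bmod 2\}$. Then
$$Z_{W_1}=\frac14\sum_Lm^2n^2\,w,\qquad Z_Y=\frac1{24}\sum_L(m^4-m^2)\,w.\tag{8}$$

Let $R_{ee}$, $R_{eo}$ and $R_{oo}$ be the sums of $m^2w$ over the pairs $(m,n)\in\mathbb Z^2$ of parity (even, even), (even, odd) and (odd, odd). By (1),
$$2Z_O-Z_P=\tfrac18(R_{ee}+R_{eo}),\qquad 2Z_{W_2}-Z_W=\tfrac14(R_{oo}-R_{eo}).\tag{9}$$

### 4.3 The hexagonal identity

Write $m+i\sqrt3\,n=\rho e^{i\theta}$. This identifies $L$ with the hexagonal lattice $2\mathbb Z[e^{i\pi/3}]$. Rotation by $\pi/3$ preserves both this lattice and the weight $w$.

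Averaging over the six rotations kills $\cos2\theta$ and $\cos4\theta$. It therefore replaces $m^4=\rho^4\cos^4\theta$ by $3\rho^4/8$. Likewise it replaces $m^2n^2=\frac13\rho^4\cos^2\theta\sin^2\theta$ by $\rho^4/24$. Hence
$$\sum_Lm^4\,w=9\sum_Lm^2n^2\,w .$$

Combining this with (8) and (9) gives
$$36Z_{W_1}-24Z_Y=\sum_Lm^2\,w=R_{ee}+R_{oo}=8(2Z_O-Z_P)+4(2Z_{W_2}-Z_W).$$
Dividing by $4$ and rearranging yields (7). $\square$

*Check.* Both sides of (7) begin $12+8q^3+90q^8+4q^9+204q^{12}+96q^{15}+\cdots$.

## 5. Questions left open

1. The symmetric space in Theorem 1 has a local Euclidean factor. The theorem does not decide whether a symmetric space of compact type, such as a round sphere, can be isospectral to a manifold that is not locally symmetric.
2. The dimensions 6, 8 and 4 in Theorems 1–3 are not claimed to be minimal.
3. It remains open whether a *connected* closed orbifold with singularities can be isospectral to a manifold. By Theorem 4, any proof that it cannot must use connectedness.
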